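\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\M}{\mathsf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathsf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title{Scattering amplitudes with exact elastic unitarity\\ at every allowed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct four-dimensional amplitudes of identical scalars that satisfy maximal analyticity, crossing, elastic unitarity for all spins and inelastic unitarity at all energies, with no restriction to weak coupling. The input is any amplitude with a once-subtracted Mandelstam representation and H\"older continuous boundary values that obeys the inequalities $|S_J|\le1$. The output is an amplitude with exact elastic unitarity that is arbitrarily close to the input at low energies. It is polynomially bounded, has continuous boundary values, and has the Landau curves required by the Mandelstam equation. Elastic unitarity therefore does not shrink the region of couplings accessible to the primal S-matrix bootstrap. We also obtain elastic amplitudes with repulsive quartic coupling. The proof is a fixed point argument in the continuum and uses no numerics.
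\end{abstract}

\section{Introduction and summary of results}

Unitarity constrains the two-to-two amplitude of a gapped theory in two ways. At all energies the partial waves lie in the unit disc. Below the first production threshold they lie on its boundary. The first condition is convex, and the numerical bootstrap uses it to chart the allowed low-energy couplings \cite{Paulos,GS,islands}. The second is not convex. How to impose it, and how much of the allowed region would survive, has remained an open question \cite{CSZ}.

Amplitudes that obey both conditions have been obtained by solving Mandelstam's nonlinear equation \cite{Mandelstam}. Atkinson and Kupsch proved that solutions exist when the spectral functions are small \cite{Atkinson,Kupsch}. Tourkine and Zhiboedov \cite{TZ} solved the equations numerically, taking the multi-particle data and the quartic coupling $\lambda$ as input. In four dimensions their iteration converges for $0\le\lambda\lesssim5\pi$, and they list the extension to larger couplings as an open direction. Neural optimizers have since reached $\lambda=44\pi$, again numerically \cite{GLTZ}. The convex bootstrap allows both signs of $\lambda$, and values up to about $85\pi$.

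In this paper we treat the multi-particle data as an output. This lets us prove that elastic unitarity can be imposed near any point of the convex region.

We now describe the set-up. There is one scalar of mass $m=1$, with $\mathbb Z_2$ symmetry and no bound states, and $s+t+u=4$. Let $\Omega=\mathbb C\setminus[4,\infty)$. We consider amplitudes
\begin{equation}
T=\Sym B\equiv B(s,t)+B(t,s)+B(s,u)+B(u,s)+B(t,u)+B(u,t),
\end{equation}
where $B$ is holomorphic on $\Omega\times\Omega$ and $\overline{B(\bar s,\bar t)}=B(s,t)$. Maximal analyticity and crossing are then manifest. We call $T$ \emph{regular} if $B$ is polynomially bounded and locally H\"older continuous up to each side of the cuts. A regular amplitude has a Mandelstam representation with finitely many subtractions. Our normalization is
\begin{equation}
T=\sum_{J\ {\rm even}}(2J+1)f_J(s)P_J(z),\qquad S_J=1+2i\varphi f_J,\qquad \varphi=\sqrt{1-4/s},
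\end{equation}
with $z=1+2t/(s-4)$. The coupling of \cite{TZ} is $\lambda=32\pi\,T(\frac43,\frac43)$.

\paragraph{Unitarity inequalities.} For all even $J$ and $s\ge4$,
\begin{equation}\label{ineq}
|S_J|\le1,\qquad\text{or equivalently}\qquad \Im f_J\ge\varphi|f_J|^2 .
\end{equation}

\paragraph{Elastic unitarity.} For all even $J$ and $4\le s\le16$,
\begin{equation}\label{elastic}
|S_J|=1 .
\end{equation}
For a regular amplitude this implies the Mandelstam equation. In particular, the double spectral density in the elastic strip vanishes below the Landau curve $t=16s/(s-4)$.

\paragraph{Admissible input.} We call $T$ \emph{admissible} if it obeys \eqref{ineq}, and if $|B|$ and its H\"older constants on unit balls, for some exponent $\mu_0>0$, are bounded by $C(1+|s|+|t|)^{a_0}$ with $a_0<1$. One subtraction is then enough. Every polynomial $\rho$-ansatz of \cite{Paulos} that obeys \eqref{ineq} is admissible. No smallness is assumed.

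\medskip
Let $\mathcal D$ be the part of the physical sheet where at least two of $s,t,u$ have real part below $4$. It contains the Mandelstam triangle and the cut $s$-plane at fixed $0\le t<4$.

\begin{theorem}
For every admissible $T$, every compact set $\mathcal K\subset\mathcal D$ and every $\varepsilon>0$, there is a regular amplitude $T'$ that satisfies \eqref{ineq} and \eqref{elastic}, with $|T'-T|<\varepsilon$ on $\mathcal K$.
\end{theorem}

\subsection{Basic idea of the construction}

We call $\Im f_J-\varphi|f_J|^2$ the \emph{defect}. It must be removed for $s\le16$ and kept non-negative above. The defect is not small, so removing it with an ordinary dispersion integral would change the amplitude by a finite amount. We remove it in four steps, each of which has a small effect on $\mathcal D$.
\begin{itemize}
\item Close to threshold the phase space is small, and a dispersion integral suffices.
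\item We push the $t$-channel cut of the defect to a large value $R$, one unit at a time. The tool is a function with a prescribed double spectral density which is nevertheless small in all physical regions.
\item We remove the spins $J>L$ with a dispersion integral that carries a Regge-type weight.
\item Finitely many partial waves remain. We put them on the unit circle with narrow resonances.
\end{itemize}
Crossing couples the four steps, and we close them with one application of the Schauder--Tychonoff theorem. Inelastic unitarity at large spin then follows from the positivity of the double spectral density along the Landau curve.

Several ingredients have earlier sources. Martin observed that narrow resonances can hide the difference between \eqref{ineq} and \eqref{elastic} \cite{Martin}. Our last step uses CDD poles \cite{CDD}, which were added to the weakly coupled problem in \cite{AW}. The optimal partial waves of the dual bootstrap are known to come out elastic \cite{GS}, but they do not define a complete amplitude. The kernel in the second step is a simplified Baker--Coon series \cite{BC}, smeared over masses; smeared dual amplitudes appear in \cite{smear}. Using multi-particle data to cancel production was studied numerically in \cite{GLTZ} under the name Aks screening. The positivity near the Landau curve is that of Mahoux and Martin \cite{MM}. The logarithmic weights and the use of a positive reference amplitude follow \cite{Atkinson,Kupsch}.

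\subsection{Summary of results and plan of the paper}

The theorem has two direct consequences.
\begin{itemize}
\item A closed constraint on Taylor coefficients at the crossing-symmetric point that holds for all regular amplitudes obeying \eqref{ineq} and \eqref{elastic} also holds for all admissible amplitudes.
\item There are regular amplitudes obeying \eqref{ineq} and \eqref{elastic} with $\lambda<0$. For this sign the iteration of \cite{TZ} has no continuum limit in their numerical tests.
\end{itemize}
The number of subtractions of $T'$ is finite but grows as $\varepsilon\to0$. Its multi-particle double spectral density is not zero, so $T'$ is not one of the quasi-elastic or two-particle reducible amplitudes of \cite{TZ,GLTZ}.

In section~\ref{s:tools} we collect the tools. In section~\ref{s:prep} we deform $T$ so that the unitarity inequalities become strict. In section~\ref{s:alg} we construct $T'$ and prove elastic unitarity. In section~\ref{s:inel} we prove inelastic unitarity. Section~\ref{s:low} completes the proof and treats the low-energy observables, and section~\ref{s:concl} lists open directions. Three lemmas are proved in the appendices.

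\section{Basic concepts}\label{s:tools}

Fix $a$ with $\max(a_0,0)<a<1$, and an exponent $0<\mu<\min(\mu_0/2,1/8)$. Let
\begin{equation}
w(x)=\frac{(x+x_0)^a}{\log^2(x+x_0)},\qquad d(t)=\frac{{\rm dist}(t,[4,\infty))}{4+|t|},\qquad r_0=10^3,
\end{equation}
with $x_0$ so large that $w$ is increasing. Let $\chi$ be a smooth decreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The parameters of the proof are fixed in the order
\begin{equation}\label{order}
\eps_0,\quad\eps_1,\quad\delta,\quad\kappa,\quad R,\quad\eta,\quad\eps,\quad q_1,q_1',\dots,q_n,q_n',\quad L,\quad N .
\end{equation}
Constants may depend on $T$ and on parameters already fixed, but never on later ones. A constant multiplying an explicit power of $\delta$, $\eta$ or $\eps$ is independent of that parameter.

We use Privalov's theorem throughout: the Cauchy transform is bounded on compactly supported H\"older functions \cite{Musk}. It applies in each variable to \emph{mixed H\"older} functions, meaning $C^\mu$ in one variable with values in $C^\mu$ in the other.

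\subsection{Partial waves}

For any $G(s,t)$ put $G_J=\frac12\int_{-1}^1P_JG\,dz$. Write $z=\cosh\xi(t)$, so that $\sinh(\xi/2)=\sqrt{t/(s-4)}$. Then
\begin{equation}\label{xi}
\xi(t_1)+\xi(t_2)\ge\xi\big((\sqrt{t_1}+\sqrt{t_2})^2\big),\qquad 2\xi(t)=\xi\Big(4t+\frac{4t^2}{s-4}\Big).
\end{equation}
We abbreviate $Q_J(t)=Q_J(\cosh\xi(t))$. The Froissart--Gribov formula reads
\begin{equation}\label{FG}
G=\frac1\pi\int\frac{\rho(t')dt'}{t'-t}\quad\Longrightarrow\quad G_J=\frac2{\pi(s-4)}\int\rho(t')Q_J(t')\,dt' .
\end{equation}
Heine's integral $Q_J=\int_0^\infty(\cosh\xi+\sinh\xi\cosh y)^{-J-1}dy$ gives, for fixed $0<\tau<\tau'$,
\begin{equation}\label{Qb}
c\,\varphi^2e^{-J\xi(\tau')}\le Q_J(\tau)\le C\varphi^2\log s\;e^{-J\xi(\tau)} .
\end{equation}
For the lower bound one keeps only a small fixed range of $y$.

Outside the ellipse through $\tau$ we have $|Q_J(t)|\le Q_J(\tau)$. Hence, if $G$ is holomorphic on the rectangle $\Sigma_\tau=\{\Re t\le\tau,\ \Re u\le\tau,\ |\Im t|\le s+\tau\}$,
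\begin{equation}\label{contour}
|G_J|\le\frac{Q_J(\tau)}{\pi(s-4)}\oint_{\partial\Sigma_\tau}|G|\,|dt| .
\end{equation}
Let $[G]_s$ be the least constant such that $|G|\le[G]_s\,w(s)\big(\frac1{1+|t|}+\frac1{1+|u|}\big)$ on $\Sigma_{3.9}$. Equations \eqref{xi}, \eqref{Qb}, \eqref{contour} and $a<1$ give
\begin{equation}\label{square}
|G_J|^2\le C[G]_s^2\,m_J,\qquad m_J\equiv\frac{w(s)}s\,e^{-J\xi(12)} .
\end{equation}

\subsection{The unitarity integral}

We solve the unitarity equation on $I=[4,17]$, using functions that have only the $t$-channel cut. For $G$ symmetric under $t\leftrightarrow u$ and of sublinear growth, set
\begin{equation}
G^+(t)=c(s)+\frac t{2\pi i}\int_{1-i\infty}^{1+i\infty}\frac{G(t')dt'}{t'(t'-t)},\qquad \Re t<1,
\end{equation}
and continue to $\Re t>1$ by adding $G(t)$. By Liouville's theorem, $G=G^+(t)+G^+(u)$ for a suitable $c(s)$. Since $0<a<1$, this operation preserves bounds by $w$ and by $w\,d^{-1/8}$. We define
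\begin{equation}
F^\times(s,t)=F(t,s)+\big[F(t,u)+F(u,t)\big]^+ .
\end{equation}
Then $\Sym F=U(s,t)+U(s,u)$ with $U=F+F^\times$, which we call the \emph{one-sided} amplitude. For even $J$ we have $f_J=2U_J$. Put $\bar U(s,t)=\overline{U(s,\bar t)}$ and $\Im U=(U-\bar U)/2i$. Thus $\Im$ denotes the discontinuity in $s$, and we write $\Disc$ for the discontinuity in $t$. We call $U$ real if $\Im U=0$.

Let $\langle G\rangle_s(t)$ be the average of $G(t_1,t_2)$ over the direction of the intermediate momentum, where $t_1,t_2$ are the two momentum transfers. The Mandelstam functional is
\begin{equation}
\M[U,V]=\varphi\,\langle U\otimes\bar V+V\otimes\bar U\rangle_s,\qquad \M[U]=\M[U,U],\qquad \M[U]_J=2\varphi|U_J|^2 .
\end{equation}
The defect is $2(\Im U-\M[U])_J$. The following lemma is proved in appendix~\ref{a:int}.

\begin{lemma}\label{l:int}
Let $G$ be holomorphic on $\Omega^2$ with $|G|\le g(|t_1|,|t_2|)\,(d(t_1)d(t_2))^{-1/8}$, where $g$ is non-decreasing in each variable. For $\Lambda\ge r_0$ put
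\[
\mathcal G(\Lambda)=\int_1^{200\Lambda}\frac{dy}y\;g\Big(\min\big(y,\tfrac\Lambda2\big),\,\min\big(\tfrac{200\Lambda}y,\tfrac\Lambda2\big)\Big).
\]
For $s,s'\in I$, and $|t|,|t'|\le\Lambda$ in the same half-plane,
\[
|\langle G\rangle_s(t)|\le C\mathcal G,\qquad
|\langle G\rangle_s(t)-\langle G\rangle_{s'}(t')|\le C\mathcal G\Big(\frac{|s-s'|}{s-4}+\frac{|t-t'|}{4+|t|}\Big)^{1/4},
\]
with an absolute constant $C$. If the cuts of $G$ start at $\tau_1$ and $\tau_2$, the cut of $\langle G\rangle_s$ starts at $\xi=\xi(\tau_1)+\xi(\tau_2)$.
\end{lemma}

Let $\|U\|$ be the $C^\mu$ norm of $s\mapsto U(s,\cdot)$ with values in the space normed by $\sup|U|/w(|t|)$. Let $\|U\|_-$ be the same with $w\,d^{-1/8}$ in place of $w$. For $g=w\otimes w$, the logarithm in $w$ gives $\mathcal G\le Cw$. Therefore, on any subinterval of $I$,
\begin{equation}\label{bilinear}
\|\M[U,V]\|\le C\,\|U\|_-\|V\|_- ,
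\end{equation}
and $\M[U,V]$ is locally mixed H\"older up to the cut. On $[4,4+4\delta]$ the factor $\varphi$ improves $C$ to $C\delta^{1/2-\mu}$, even after multiplication by a cutoff that varies on the scale $\delta$.

We also need Mandelstam's formula \cite{Mandelstam,CSZ}. With $z_\pm=\cosh(\xi(t_1)\pm\xi(t_2))$,
\begin{equation}\label{Meq}
\Disc\M[U]=\frac{2\varphi}\pi\iint_{z_+<z}\frac{dz_1dz_2}{\sqrt{(z-z_+)(z-z_-)}}\,\Re\big[\Disc U(t_1)\,\overline{\Disc U(t_2)}\big].
\end{equation}
It vanishes unless
\begin{equation}
\zeta(s,t)\equiv1-\frac4s-\frac{16}t>0 .
\end{equation}

\subsection{Screening a double spectral density}

Let $\sigma_y(x)=(\sqrt{y-x}+\sqrt{y+1-x})^{-2}$. This function maps the complement of $[y,y+1]$ conformally onto the unit disc. It is a Stieltjes transform of a positive density, so $|\sigma_y(x)|\le\sigma_y(\Re x)$ for $\Re x<y$. In this subsection $\sigma=\sigma_{R+4}$. For $0<q<1$ consider
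\begin{equation}\label{coon}
\mathcal K_q(x,y)=\sum_{l,m\ge1}q^{lm}x^ly^m=\sum_{k\ge1}q^{k^2}(xy)^k\Big[\frac1{1-q^kx}+\frac1{1-q^ky}-1\Big].
\end{equation}
The second form is meromorphic on $\mathbb C^2$, and no term has poles in both variables. In contrast, $\mathcal K_1=xy/((1-x)(1-y))$. Define
\begin{equation}
B_q[\rho](s,t)=\iint\frac{d\sigma(s')\,d\sigma(t')}{\pi^2\sigma(s')\sigma(t')}\,\rho(s',t')\,\mathcal K_q\Big(\frac{\sigma(s)}{\sigma(s')},\frac{\sigma(t)}{\sigma(t')}\Big),\qquad \cS_q=B_1-B_q .
\end{equation}

\begin{lemma}\label{l:screen}
Let $\rho$ be mixed H\"older with compact support in $(4,R+4)^2$.
\begin{itemize}
\item[(i)] $\cS_q[\rho]$ is bounded, H\"older continuous and holomorphic on $\Omega^2$. Its double spectral density in $[4,R+4)^2$ is $\rho$. Its cuts start no earlier than the support of $\rho$.
\item[(ii)] Suppose the support of $\rho$ is at positive distance from $(-\infty,x]\times(-\infty,y]$, where $x$ or $y$ may be $+\infty$. Then for $\Re s\le x$ and $\Re t\le y$,
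\[
|B_q[\rho]|\le C|\sigma(s)\sigma(t)|,\qquad |\cS_q[\rho]|\le C(1-q)^\mu|\sigma(s)\sigma(t)|,
\]
where $C$ is independent of $q$ and proportional to the norm of $\rho$.
\item[(iii)] If $\rho\ge0$, then $\Im B_q[\rho]$ has non-negative partial waves at all energies, and the same holds with $s$ and $t$ exchanged.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{coon}, the discontinuity of $B_q$ for $s<R+4$ is a polynomial in $\sigma(t)$. So $B_q$ has no double spectral density in the square, while $B_1$ has density $\rho$. This gives (i).

For (ii), a partition of unity and the symmetry $s\leftrightarrow t$ reduce the claim to a $\rho$ supported in $t'\ge y_1>y$. Expanding in $\sigma(t)$,
\begin{equation}\label{expand}
B_q[\rho]=\sum_{m\ge1}\sigma(t)^m\,b_m\big(q^m\sigma(s)\big),\qquad b_m(x)=\frac x\pi\int\frac{\beta_m(\sigma')\,d\sigma'}{\sigma'(\sigma'-x)},
\end{equation}
where $\beta_m=\frac1\pi\int\rho\,\sigma(t')^{-m-1}d\sigma(t')$. The function $b_m(x)/x$ has H\"older norm at most $C\sigma(y_1)^{-m}$ on each closed half-plane. Since $|\sigma(t)|\le\sigma(y)<\sigma(y_1)$ and $1-q^m\le m(1-q)$, the series gives both bounds.

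If $\rho\ge0$, then $\Im b_m\ge0$ in the upper half-plane. The function $\sigma(t)$ has non-negative partial waves by \eqref{FG}, and so do its powers. This gives (iii).
\end{proof}

\section{Preparing the amplitude}\label{s:prep}

We first open a small gap above threshold. Let $\tilde T(s,t)=T(\tilde s,\tilde t)$, where
\begin{equation}
\tilde x=\tfrac43+\frac{x-\frac43}{1+3\delta/2}.
\end{equation}
This respects crossing and moves the thresholds to $4+4\delta$. The scattering angle becomes $\tilde z=\varkappa z$ with $\varkappa=(s-4)/(s-4-4\delta)>1$. Differentiation and multiplication by $z$ preserve positivity of Legendre coefficients. Taylor's formula then shows that $P_J(\varkappa z)-P_J(z)$ has non-negative Legendre coefficients. The partial wave series of $\Im T$ converges at $\tilde z$, so
\begin{equation}\label{dil}
\Im\tilde T_J(s)\ge\Im f_J(\tilde s),\qquad s\ge4+4\delta .
\end{equation}

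Next we add a reference amplitude $\Sym g_1(s)g_2(t)$. Let $g_1$ be the Stieltjes transform of a non-negative density supported in $[4+2\delta,12]$, equal to $(s-4)^{1/4}$ on $[4+3\delta,11]$, and bounded in $C^{1/4}$ uniformly in $\delta$. Let $g_2$ be the once-subtracted transform of a smooth non-negative density that vanishes below $9$ and equals $w$ above $10$. Choose its subtraction constant so that $g_2\ge1$ on $[-20,5]$. Then $|g_1(x)|\le C/(1+|x|)$ and $|g_2(x)|\le Cw(|x|)$, so $[\Sym g_1g_2]_s\le C$. By \eqref{FG} and \eqref{Qb},
\begin{equation}\label{ref}
\Im(\Sym g_1g_2)_J=2g_{2,J}\Im g_1+2g_{1,J}\Im g_2\ge c\,\varphi^{1/2}m_J,\qquad s\ge4+3\delta,
\end{equation}
and the left side is non-negative for all $s$. The prepared amplitude is
\begin{equation}
T_0=\Sym B_0,\qquad B_0=(1-\eps_0)B(\tilde s,\tilde t)+\eps_1g_1(s)g_2(t).
\end{equation}

\begin{lemma}\label{l:margin}
Fix $\eps_0$, then take $\eps_1$ and then $\delta$ small enough. There is $c_0>0$, independent of $\delta$, such that for $s\ge4+3\delta$, even $J$, and any $G$ with $[G]_s\le\delta^{1/8}$,
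\begin{equation}\label{margin}
\Im T_{0,J}-\varphi\,|T_{0,J}+G_J|^2\ge c_0\,\varphi^{1/2}m_J .
\end{equation}
\end{lemma}

\begin{proof}
If $s-4\le\sqrt\delta$, then \eqref{square} bounds the quadratic term by $C\varphi m_J\le C\delta^{1/8}\varphi^{1/2}m_J$, and \eqref{ref} dominates it.

Otherwise compare $\tilde T$ with $T$ evaluated at energy $\tilde s$ and at the original angle $z$. On $\Sigma_{3.9}$ the two momentum transfers differ by $O(\sqrt\delta)$. By Cauchy's estimate the difference has $[\,\cdot\,]_s\le C\sqrt\delta$. So $T_{0,J}+G_J=(1-\eps_0)f_J(\tilde s)+e_J$ with $|e_J|^2\le C(\eps_1^2+\delta^{1/4})m_J$. Convexity gives
\begin{equation}\label{convex}
|(1-\eps_0)f+e|^2\le(1-\eps_0)|f|^2+|e|^2/\eps_0 .
\end{equation}
Now use \eqref{ineq} at $\tilde s$, together with \eqref{dil} and \eqref{ref}, and take $\eps_1\ll\eps_0$.
\end{proof}

The reference amplitude is strictly positive at $(s,t)=(4,0)$. Changing $\eps_1$ slightly, we may assume that $|T_0(4,0)|$ stays bounded away from zero as $\delta\to0$. Note also that $\|B_0+B_0^\times\|\le C$ uniformly in $\delta$.

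\section{Algorithm}\label{s:alg}

\subsection{The ansatz and the unknowns}

We mark the following points near threshold:
\begin{equation}
s_\flat=4+\delta,\quad s_c=4+\tfrac98\delta,\quad s_*=4+\tfrac54\delta,\quad s_\infty=4+\tfrac32\delta,\quad s_k=s_\infty+2^{-k-1}\delta .
\end{equation}
Put $E=10^4/\delta$. The Regge weight is $b(t)^{\gamma(s)}$, where
\begin{equation}
b(t)=\big(\kappa^{-2}+(1-t/R)^\kappa\big)^{1/\kappa},\qquad \gamma=L\omega,\qquad \omega(s)=2\,\frac{\sigma_{20}(s)-\sigma_{20}(s_c)}{\sigma_{20}(s_*)-\sigma_{20}(s_c)} .
\end{equation}
The exponent is negative for $s<s_c$ and is at least $2L$ on $[s_*,17]$. With $x_+=\max(x,r_0)$ we also define
\begin{equation}
\bb(x)=\big(\kappa^{-2}+(x_+/R)^\kappa\big)^{1/\kappa},\qquad p(x)=\frac{x_+}{R\,\bb(x)}\le1 .
\end{equation}
The norm $\|\cdot\|_L$ is defined like $\|\cdot\|$, with $w\,p^L$ in place of $w$, on functions holomorphic for $t\notin[R,\infty)$. The small number $\kappa$ and the large integer $R>E+2$ are fixed in appendix~\ref{a:hi}.

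We call the region $0\le\zeta\le2\eta$, $s\in I$, the \emph{band}. Take $\eta$ so small that $\zeta(s_\flat,E)>2\eta$, and that
\begin{equation}\label{band}
\xi(t)<\xi(4)+\xi(s_\flat)\qquad\text{on the band, for }t\le E .
\end{equation}
On this part of the band, \eqref{Meq} involves only $t_1,t_2<s_\flat$. The rest of the band has $s<s_\flat$.

Densities given on $I$ are extended to $[17,18]$ by $G(s)=(18-s)G(17)$. We use the dispersion integrals
\begin{equation}
\cC G(s)=\frac1\pi\int_4^{18}\frac{G(s')ds'}{s'-s},\qquad \cC_0G(s)=\cC G(s)-\frac{\sigma_{20}(s)}{\sigma_{20}(s_c)}\,\cC G(s_c),
\end{equation}
both at fixed $t$. The amplitude will be
\begin{equation}\label{ansatz}
T'=\Sym\Big[B_0+\eta B_*+\eta B_{\rm MP}+\cC A+\sum_{k=1}^nF_k+F_{\rm hi}+F_{\rm lo}\Big],\qquad n=R-17 .
\end{equation}
Here $B_*=g_*(s)\sigma_R(t)$ and $B_{\rm MP}=g_{\rm MP}(s)g_{\rm MP}(t)$. The functions $g_*$ and $g_{\rm MP}$ are Stieltjes transforms of smooth densities that are positive exactly on $(s_\infty,18)$ and $(16,22)$, respectively.

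There are four unknowns. All are real functions of $(s,t)$, holomorphic in $t$.
\begin{itemize}
\item $A$ is defined for $s\in I$ and $t\notin[20,\infty)$, vanishes at $s=4$, and obeys $\|A\|\le\delta^{1/4}$.
\item $X$ is holomorphic for ${\rm dist}(s,I)<\frac14$ and $t\notin[s_\flat,\infty)$, and obeys $|X|\le C_1\eps\,w\,d^{-1/8}$. It stands for the crossed terms of $F_2,\dots,F_n$, $F_{\rm hi}$ and $F_{\rm lo}$.
\item $\hat A$ vanishes for $s\le s_c$ and obeys $\|\hat A\|_L\le e^{-L}$. We set $F_{\rm hi}=b^\gamma\cC_0\hat A$.
\item $\hat Y$ vanishes at $s=s_c$ and is holomorphic in $s$ on a thin rectangle $\mathcal U$, specified in section~\ref{s:lo}. It obeys $\|\hat Y\|_L\le e^{-L}$, with the H\"older norm taken over $I\cup\overline{\mathcal U}$.
\end{itemize}
These conditions define a convex set $\mathcal B$. We now build a map from $\mathcal B$ to itself. Every estimate in this section is uniform on $\mathcal B$.

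\subsection{Near the threshold and the Landau curve}

Let $U_0$ be the one-sided amplitude of the first four terms in \eqref{ansatz}. Its norm is bounded independently of $\delta$. Put $\theta_0=\chi((s-4-2\delta)/\delta)$ and
\begin{equation}
A_{\rm b}(s,t)=\frac{1-\theta_0(s)}\pi\int\frac{dt'}{t'-t}\,\chi\Big(\frac{\zeta(s,t')}\eta\Big)\Disc\M[U_0](s,t') .
\end{equation}
By Lemma~\ref{l:int}, $\Disc\M[U_0]$ is $C^{1/4}$ in the kinematic variables and vanishes at $\zeta=0$. The cut-off density therefore has mixed H\"older norm $O(\eta^{1/4-2\mu})$, and so does $A_{\rm b}$.

The terms $\theta_0\M[U_0]$ and $A_{\rm b}$ will be part of $A$. What remains of the defect, apart from the contributions of $B_*$ and $B_{\rm MP}$, is
\begin{equation}
D_0=\Im(B_0+B_0^\times)+A_{\rm b}-(1-\theta_0)\M[U_0].
\end{equation}
It vanishes for $s\le s_0$. We have $[\Sym\cC A]_s\le C\delta^{1/4}$ and $|A_{{\rm b},J}|\le C\eta^{1/4-2\mu}e^{-J\xi(19)}$. So for small $\eta$, Lemma~\ref{l:margin} gives $D_{0,J}\ge0$ for all even $J$.

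\subsection{Pushing the cut of the defect}\label{s:push}

Let $t_k=19+k$, so that $t_n=R+2$. Divide $[s_k,s_{k-1}]$ into three equal parts. Let $\theta_k$ fall smoothly from $1$ to $0$ on the first part, and let $\phi_k\ge0$ rise from $0$ to $1$ on the last. The function $\phi_1$ stays equal to $1$ up to $E$, the others up to $17$, and each then falls to $0$ within one unit.

Let $\tau_1$ be an interior point of the last part of $[s_1,s_0]$, and let $\tau_k=t_k-2$ for $k\ge2$. Let $\psi_k\ge0$ be a smooth bump supported just below $\tau_k$: inside that last part for $k=1$, and inside $[\tau_k-1,\tau_k]$ otherwise. For $s<R+4$, $\Im B_1[\phi_k\otimes\psi_k]$ equals $\phi_k(s)$ times a Stieltjes function whose density is at least $\psi_k$. By \eqref{FG} and \eqref{Qb} we can normalize $\psi_k$ so that
\begin{equation}\label{bump}
\big(\Im B_1[\phi_k\otimes\psi_k]\big)_J\ge3e^{-J\xi(\tau_k)}\qquad\text{wherever }\phi_k=1 .
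\end{equation}

We define recursively
\begin{align}
\rho_1&=\chi(s-E+1)\,\chi(t-E+1)\Disc\Im B_0, &\rho_k&=\chi(t-t_k+1)\Disc D_{k-1}\quad(k\ge2),\nonumber\\
F_k&=-\cS_{q_k}[\rho_k]+\eps\,B_{q_k'}[\phi_k\otimes\psi_k], &\Delta_k&=\M[U_k]-\M[U_{k-1}],\\
U_k&=U_{k-1}+\check F_k, &D_k&=D_{k-1}+\Im\check F_k-(1-\theta_k)\Delta_k .\nonumber
\end{align}
Here $\check F_1=F_1+F_1^\times+X$, and $\check F_k=F_k$ for $k\ge2$. The first step removes the double spectral density of $B_0$ from the square $[4,E]^2$. Step $k$ removes the cut of the defect below $t_k$.

The mixed H\"older norm of $\rho_k$ may be very large. However, it is bounded on $\mathcal B$ in terms of the parameters of the earlier steps. We can therefore choose $q_k$ so close to $1$ that $\cS_{q_k}[\rho_k]$ is smaller than $\eps$ in each of the finitely many uses of Lemma~\ref{l:screen}(ii) below. The second term of $F_k$ is $O(\eps)$ away from its support, uniformly in $q_k'$. In particular, $\check F_k=O(\eps)$ on $\Sigma_{3.9}$ and on the support of $\theta_k$. By \eqref{bilinear},
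\begin{equation}\label{thetak}
\|\theta_k\Delta_k\|=O(\eps).
\end{equation}

\begin{lemma}\label{l:push}
There is $J_*$, independent of $\eps$, for which the $q_k,q_k'$ can be chosen as follows. For $1\le k\le n$, $D_k$ vanishes for $s\le s_k$, is holomorphic for $t\notin[t_k,\infty)$, and has no discontinuity where $\zeta\le\eta$. For even $J$,
\begin{equation}\label{almost}
D_{k,J}\ge-\eps\,e^{-J\xi(t_k-1)}\quad(J\ge J_*),\qquad D_{k,J}\ge-C\eps\quad(J<J_*).
\end{equation}
\end{lemma}

\begin{proof}
The cut of $\Delta_1$ starts at or beyond the Landau curve, which lies above $20$ for $s\in I$. For $k\ge2$ the cut of $F_k$ starts at or beyond $t_k-3$, so by \eqref{xi} that of $\Delta_k$ starts beyond $t_k$. By \eqref{band}, no $\Delta_k$ has a discontinuity on the band for $s\ge s_\flat$. The term $A_{\rm b}$ cancels the discontinuity of $(1-\theta_0)\M[U_0]$ for $\zeta\le\eta$. With Lemma~\ref{l:screen}(i), this proves the statements about supports.

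By \eqref{contour}, $|U_{k,J}|\le Ce^{-J\xi(3.9)}$ and $|\check F_{1,J}|\le C\eps e^{-J\xi(3.9)}$. For $k\ge2$ we have $|F_{k,J}|\le C\eps e^{-J\xi(t_k-4)}$. By \eqref{xi}, $2\xi(3.9)>\xi(20)$ on $I$, and $\xi(3.9)+\xi(t_k-4)>\xi(t_k)$. Hence $|\Delta_{k,J}|\le C\eps e^{-J\xi(t_k)}$. The constant does not depend on $\eps$ or on the $q$'s. Choose $J_*$ so that this is at most $\frac\eps2e^{-J\xi(t_k-1)}$ for $J\ge J_*$, $s\ge s_\flat$ and all $k$. The bound for $J<J_*$ follows from $D_{0,J}\ge0$, since each step changes $D_J$ by $O(\eps)$.

Let $Z_k$ be $D_{k-1}$ plus the contribution of $-\cS_{q_k}[\rho_k]$ to $\Im\check F_k$. Choose $q_k$ so that this contribution has partial waves bounded by $\eps e^{-J\xi(\tau_k)}$. By induction, $Z_{k,J}\ge-2\eps e^{-J\xi(\tau_k)}$ for $J\ge J_*$, and $Z_k$ vanishes for $s\le s_{k-1}$. The cut of $Z_k$ starts at $t_k$. So there is $J_k$, depending on $q_k$, with $|Z_{k,J}|\le\frac\eps2e^{-J\xi(t_k-1)}$ for $J>J_k$.

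Only now do we choose $q_k'$. By \eqref{bump} and Lemma~\ref{l:screen}(ii), we can arrange that the second term of $F_k$ contributes at least $2\eps e^{-J\xi(\tau_k)}$ for $J\le J_k$, wherever $\phi_k=1$. By Lemma~\ref{l:screen}(iii) its contribution is never negative. Adding the three terms gives \eqref{almost}.
\end{proof}

For $k=1$ we make the same choices on the larger range $s\le E$. Let $a_J=\Im(\Sym F_1)_J$. Since $\Im T_0$ with its corner removed has no cut below $t=E$, we obtain
\begin{equation}\label{corner}
a_J\ge0\quad(J\le J_1),\qquad \Im T_{0,J}+a_J\ge-\eps\,e^{-J\xi(19)}\quad(J>J_1).
\end{equation}
Here $J_1$ may be taken as large as we like.

Finally, put $D=D_n+\eta\Im B_*$. For $s\ge s_n$ the second term has partial waves at least $c\,e^{-J\xi(R+1)}$, and $t_n-1=R+1$. So for small $\eps$,
\begin{equation}\label{Dpos}
D_J\ge0\quad\text{for all even }J .
\end{equation}
The function $D$ vanishes for $s\le s_\infty$, and its cut starts at $t=R$.

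\subsection{High spins}

Let $L$ be even, and let $D^{>L}=D-\sum_{J\le L}(2J+1)D_JP_J(z)$. Define
\begin{equation}
\hat F=\cC_0\hat A+\hat Y,\qquad V=U_n+b^\gamma\hat F,\qquad H=\M[V]-\M[U_n].
\end{equation}
Both $\hat F$ and $H$ vanish at $s=s_c$, so we may cut $H$ there without losing H\"older continuity. Let $\Pi H$ be $b^{-L/2}$ times the Taylor polynomial of $b^{L/2}H$ at $t=0$ of degree less than $L/2$. The new values of $\hat A$ and $A$ are
\begin{align}
\hat A'&=b^{-\gamma}\big[-D^{>L}+\one_{s>s_c}(H-\Pi H)\big],\label{Ahat}\\
A'&=\theta_0\M[U_0]+A_{\rm b}+\sum_{k=1}^n\theta_k\Delta_k+\one_{s<s_c}H+\one_{s>s_c}\Pi H .\label{Anew}
\end{align}
The following lemma is proved in appendix~\ref{a:hi}.

\begin{lemma}\label{l:hi}
For $L$ large enough, $\|\hat A'\|_L\le e^{-L}$, and the last two terms of \eqref{Anew} have norm at most $\eps$. Moreover,
\begin{equation}\label{three}
|b(t)^{\gamma(s)}|\,p(|t|)^L\le1\qquad\text{if}\quad\Re s\le s_\flat,\quad\text{or}\quad|s|\ge60,\quad\text{or}\quad|t|\le\sqrt R .
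\end{equation}
\end{lemma}

The first term of \eqref{Anew} has norm $O(\delta^{1/2-\mu})$. With \eqref{thetak} this gives $\|A'\|\le\delta^{1/4}$.

\subsection{Low spins}\label{s:lo}

For even $J\le L$ let $S_J=1+4i\varphi V_J$, and introduce the $K$-matrix $K_J=i(1-S_J)/(1+S_J)$. Unitarity means $\Im K_J\ge0$, with equality in the elastic case. We replace the density $\Im K_J$ by point masses.

Choose closed intervals $I_0,I_1\subset(s_*,17)$ such that $[s_\infty,16]$ lies in the interior of $I_0$, and $I_0$ in the interior of $I_1$. Let $\chi_0$ be a cutoff supported in $I_0$ and equal to $1$ on $[s_\infty,16]$. Let $\theta_{\rm lo}$ be a cutoff supported in $(s_*,17)$ and equal to $1$ on $I_1$. Put $v_J=\chi_0\max(\Im K_J,0)$. Divide $I_0$ into $N$ equal intervals with midpoints $x_j$, and let $\pi c_{J,j}$ be the integral of $v_J$ over the $j$-th interval. Set
\begin{equation}\label{CDD}
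\tilde K_J=K_J+\theta_{\rm lo}\Big(\sum_{j=1}^N\frac{c_{J,j}}{x_j-s}-\cC v_J\Big),\qquad \tilde S_J=\frac{1+i\tilde K_J}{1-i\tilde K_J}.
\end{equation}
The corresponding change of the one-sided amplitude is $h$, and we define
\begin{equation}
h=\sum_{J\le L\ {\rm even}}(2J+1)\frac{\tilde S_J-S_J}{4i\varphi}P_J(z),\qquad \hat h=b^{-\gamma}h,\qquad F_{\rm lo}=b^\gamma\cC_0\Im\hat h .
\end{equation}
The new values of the two remaining unknowns are
\begin{equation}
\hat Y'=\cC_0\Im\hat h-\hat h,\qquad X'=\sum_{k\ge2}F_k^\times+F_{\rm hi}^\times+F_{\rm lo}^\times .
\end{equation}
The following lemma is proved in appendix~\ref{a:lo}.

\begin{lemma}\label{l:lo}
Let $\mathcal U$ be a sufficiently thin rectangle with base $I_1$, symmetric about the real axis. Then $h$ is H\"older continuous, and it is bounded on compact sets of $t$ uniformly in $N$. The function $\hat Y'$ is holomorphic on $\mathcal U$, and $\|\hat Y'\|_L\to0$ as $N\to\infty$. The quantity $(1+|s|)\,|\cC_0\Im\hat h|/(w\,p^L)$ is bounded by $C(1+|\log d(s)|)$, and it tends to zero uniformly for $s$ outside any neighborhood of $I_0$.
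\end{lemma}

To bound $X'$ we need $F(t,s)$, $F(t,u)$ and $F(u,t)$ for $s$ near $I$, the last two with $\Re t\ge0$. For $F_k$ with $k\ge2$ these are $O(\eps)$ by Lemma~\ref{l:screen}(ii). The constant comes from the bumps and does not depend on $C_1$, so we use it to define $C_1$. For $F_{\rm hi}$ and $F_{\rm lo}$ each of these points lies in one of the regions \eqref{three}. Thus $F_{\rm hi}^\times=O(e^{-L}w)$. By Lemma~\ref{l:lo}, $F_{\rm lo}^\times\,d^{1/8}/w\to0$ uniformly as $N\to\infty$. Hence for large $N$ the map sends $\mathcal B$ to itself.

\subsection{The fixed point}

Give $\mathcal B$ the topology of uniform convergence on compact sets that avoid the $t$-cut. It is compact by the theorems of Montel and Arzel\`a--Ascoli.

The map is continuous in this topology. Dispersion integrals converge because their densities converge and are uniformly H\"older. Unitarity integrals converge because their contours are compact. Their discontinuities converge by the equicontinuity in Lemma~\ref{l:int}. The functions $\tilde S_J$ converge boundedly away from the points $x_j$, which suffices for their dispersion integrals. The Schauder--Tychonoff theorem now gives a fixed point.

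At the fixed point, the one-sided amplitude of $T'$ is $V+h$. We have $\M[V]=\M[U_0]+\sum_k\Delta_k+H$. Adding \eqref{Anew} and $b^\gamma$ times \eqref{Ahat}, and using the definition of $D$, we find
\begin{equation}
\Im V-\M[V]=D-D^{>L}+\eta\Im(B_{\rm MP}+B_{\rm MP}^\times),\qquad s\in I .
\end{equation}
The last term vanishes for $s\le16$ and has non-negative partial waves above. So the partial waves with $J>L$ are elastic for $s\le16$ and obey \eqref{ineq} for $s\le17$.

For $J\le L$, \eqref{Dpos} shows that $\Im K_J\ge0$, and $\Im K_J=0$ for $s\le s_\infty$. Then \eqref{CDD} gives $\Im\tilde K_J=(1-\chi_0)\Im K_J$, which is non-negative and vanishes for $s\le16$. We have proved \eqref{elastic}, and \eqref{ineq} for $s\le17$.

Every density in \eqref{ansatz} is locally H\"older in both variables and polynomially bounded. Therefore $T'$ is regular.

\section{Inelastic unitarity}\label{s:inel}

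From now on $f_J$ denotes the partial waves of $T'$. It remains to prove \eqref{ineq} for $s\ge17$. The function $A$ was not screened, and its double spectral density $\rho_A=\Disc A$ supplies the particle production required by the Aks theorem \cite{Aks}. We show that this production dominates all the errors.

\subsection{The sign of the double spectral density}

\begin{lemma}\label{l:sign}
At the fixed point:
\begin{itemize}
\item[(i)] $\rho_A\ge0$ if $s\le s_\flat$ or $\zeta\le\eta$, and $\rho_A\ge-C\eps\,w(t)$ everywhere;
\item[(ii)] $\rho_A\ge c\,w(t)$ for $4+\delta/2\le s\le s_\flat$, $t\ge E$, and also for $\eta/8\le\zeta\le\eta/4$, $21\le t\le E$.
\end{itemize}
The constants do not depend on $\eps$ or on later parameters.
\end{lemma}

\begin{proof}
\emph{The band, $t\le E$.} Here \eqref{Meq} involves only $t_j<s_\flat$, where $\Disc U_0$ is the full $t$-channel absorptive part of $T'$. Its partial wave series converges for $s\in I$ and has non-negative terms. So it is at least $\varphi(t_j)|f_0(t_j)|^2\ge c\sqrt{t_j-4}$, because $f_0$ is close to $T_0(4,0)$. Thus $\Disc\M[U_0]$ is non-negative on this part of the band, and bounded below on its compact subsets with $\zeta>0$. In particular the density of $A_{\rm b}$ is non-negative. For $\zeta\le\eta$ we have $\rho_A=\Disc\M[U_0]$. This proves the claims on this part of the band.

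\emph{The region $s\le4+4\delta$.} The discontinuity of $\tilde T$ is non-negative here, by its partial wave expansion. The reference amplitude contributes
\[
\eps_1\Im g_1(t)\,[g_2(s)+g_2(u)]+\eps_1\Im g_2(t)\,[g_1(s)+g_1(u)].
\]
This has argument $O(\delta^{1/4})$, and modulus at least $c\eps_1w(t)$ for $t\ge10$. In that range the other terms of $\Disc U_0$ are $O(\delta^{1/4}w)$. For $t\le10$ they consist of a non-negative term from $B_*$, and of $A(t,s)+A(t,u)$. The latter is real and at least $-C\eps$, by \eqref{Anew}, because $\theta_0\M[U_0]$ and $A_{\rm b}$ have non-negative partial waves.

So, up to $O(\eps w)$, $\Disc U_0$ lies in the sector $|\arg|\le\pi/6$. The integrand of \eqref{Meq} is non-negative for values in this sector. The remainder contributes $O(\eps w)$, by Lemma~\ref{l:int} applied to a function with discontinuity $w$. Hence $\Disc\M[U_0]\ge-C\eps w$ on the support of $\theta_0$. With \eqref{Anew} this gives the second part of (i).

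\emph{The region $s\le s_\flat$.} Here $A=\M[V]$, and $V$ is the full one-sided amplitude. For $t\le17$, $\Disc V\ge0$ by the unitarity already proved. For $t\ge17$ we have $\Disc V=\Disc U_0+O(\eps w)$, by Lemma~\ref{l:screen}(ii), \eqref{three} and Lemma~\ref{l:lo}. So $\Disc V$ lies in the sector, and $\rho_A\ge0$. For the lower bound, restrict \eqref{Meq} to $17\le t_1\le18$ and $\delta t/400\le t_2\le\delta t/200$. These points lie in the integration region when $s\ge4+\delta/2$ and $t\ge E$, and the kernel there is at least $1/z$.
\end{proof}

\subsection{Partial waves above the elastic region}

For $s\ge17$, the estimates of Lemma~\ref{l:screen}(ii), \eqref{three} and Lemma~\ref{l:lo} give $[T'-T_0]_s\le\delta^{1/8}$. By Lemma~\ref{l:margin},
\begin{equation}\label{main}
\Im T_{0,J}\ge\varphi|f_J|^2 .
\end{equation}
Write $\Im f_J=\Im T_{0,J}+a_J+r_J$, with $a_J$ as in \eqref{corner}. There are three kinds of terms in $r_J$.
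\begin{itemize}
\item The terms $B_*$ and $B_{\rm MP}$, the bumps, and the direct-channel term $A_{\rm b}$ on $[17,18]$ are non-negative. For $s\le21$, $B_{\rm MP}$ contributes at least $c\,Q_J(16.5)$.
\item The crossed terms of $\cC A$ contribute $\frac4{\pi(s-4)}\int_4^{18}\rho_A(t,s)Q_J(t)\,dt$.
\item The terms $\cS_{q_k}[\rho_k]$ with $k\ge2$, $F_{\rm hi}$, $F_{\rm lo}$, and the direct-channel term $\Pi H$ on $[17,18]$ are errors.
\end{itemize}
We claim that the errors are bounded by
\begin{equation}\label{err}
C\eps\,\frac{w(s)}{s-4}\,Q_J(\tau),\qquad
\tau=\begin{cases}16.7,&17\le s\le21,\\ \text{the solution of }\zeta(\tau,s)=\eta/2,&21<s\le E,\\ s_\flat,&s>E,\end{cases}
\end{equation}
and that $a_J$ obeys the same bound for $s>E$.

For $s\le R+5$ this follows from \eqref{contour}. Indeed, $\rho_k$ is supported in $\zeta\ge\eta$ and $t\ge20$, so Lemma~\ref{l:screen}(ii) applies to both its direct and its crossed term. The crossed terms of $F_{\rm hi}$ and $F_{\rm lo}$ have no discontinuity below $s=R$, and all terms of these two functions are controlled by \eqref{three}.

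For $s>R+5$ only $F_{\rm hi}(t,s)$, $F_{\rm lo}(t,s)$ and their images under $t\leftrightarrow u$ have a discontinuity. As functions of $t$ they are holomorphic outside the compact set $\{\Re t\ge s_\flat,\ |t|\le60\}$ and vanish at infinity. On the boundary of this set they are at most $\eps\,w(s)$, by \eqref{three}. Cauchy's formula on that boundary gives \eqref{err}.

Now $Q_J(t)$ decreases with $t$. By Lemma~\ref{l:sign}, the negative part of $\rho_A(t,s)$ is $O(\eps w(s))$ and lies at $t\ge\tau$, so it also obeys \eqref{err}. In each of the three ranges there is a positive term at $t\le\tau$ whose size does not depend on $\eps$. It comes from $B_{\rm MP}$ in the first range and from Lemma~\ref{l:sign}(ii) in the other two. For small $\eps$ we conclude that
\begin{equation}\label{rJ}
a_J+r_J\ge0\quad(s>E),\qquad r_J\ge c\,e^{-J\xi(\tau)}\quad(17\le s\le E).
\end{equation}

For $s>E$, and for $s\le E$ with $J\le J_1$, unitarity follows from \eqref{main}, \eqref{corner} and \eqref{rJ}. In the remaining case use $|f_J|^2\le Ce^{-2J\xi(3.9)}$. By \eqref{xi}, $2\xi(3.9)>\xi(\tau)$ throughout $[17,E]$. So if $J_1$ was taken large enough, $\varphi|f_J|^2\le\eps e^{-J\xi(\tau)}$ for $J>J_1$. On the other hand, \eqref{corner} and \eqref{rJ} give $\Im f_J\ge(c-\eps)e^{-J\xi(\tau)}$. This proves \eqref{ineq}.

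\section{Low energy observables}\label{s:low}

\paragraph{Distance from the input.} At a point of $\mathcal D$, every pair of variables contains one with real part below $4$. So each $\Sym F_k$ is $O(\eps)$ on $\mathcal K$. If $\sqrt R$ exceeds the size of $\mathcal K$, then \eqref{three} and Lemma~\ref{l:lo} make $F_{\rm hi}$ and $F_{\rm lo}$ arbitrarily small there. The other corrections in \eqref{ansatz} are $O(\delta^{1/4})$. Finally, $T_0\to T$ on $\mathcal K$ as $\eps_0,\eps_1,\delta\to0$. This completes the proof of the theorem. By Cauchy's estimate, any finite set of Taylor coefficients at the crossing-symmetric point is approximated as well.

\paragraph{Threshold poles.} The primal ansatz often includes a term $g\sum_{x=s,t,u}(4-x)^{-1/2}$, which is important near the maximal coupling \cite{Paulos,GS}. The theorem extends to a unitary $T$ that is the sum of this term and a polynomial $\rho$-ansatz.

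To see this, note that unitarity at threshold gives $0\le g\le2$. Replace $(4-x)^{-1/2}$ by $(\beta+\sqrt{4-x})^{-1}$, multiply by $1-\eps_0$, and add the reference amplitude with $\delta=0$ and coefficient $\eps_1$. Away from threshold, the replacement changes $f_J$ by $O(\beta m_J^{1/2})$ and $\Im f_J$ by $O(\beta m_J)$. For $J\ge2$ the first bound holds at all energies, and $\Im f_J$ does not change. In these cases \eqref{ref} and \eqref{convex} give unitarity for small $\beta$. For $J=0$ near threshold, the new pole term obeys \eqref{ineq} by itself. The remainder is bounded, with imaginary part at least $c\eps_1\varphi^{1/2}-C\varphi$, so \eqref{convex} applies again. Thus $T$ is a limit of admissible amplitudes.

\paragraph{Repulsive coupling.} Consider
\begin{equation}
T_-=-g\,\Sym\frac{\sqrt{4-t}}{(\beta+\sqrt{4-s})^2},\qquad g,\beta>0,
\end{equation}
which has $\lambda<0$. We show that it is admissible for large $\beta$ and small $g$. Put $G=(\beta+\sqrt{4-t})^{-2}$ and $\sqrt{s-4}=\beta y$. Then
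\begin{equation}
\Im T_{-,J}=2g\beta y\Big[G_J-\frac{2(\sqrt{4-t})_J}{\beta^3(1+y^2)^2}\Big].
\end{equation}
For $J\ge2$ both terms are positive by \eqref{FG}. For $J=0$ we have $(\sqrt{4-t})_0\le2+\frac23\beta y$, and Jensen's inequality gives $G_0\ge(\beta+2+\frac23\beta y)^{-2}$. As $\beta\to\infty$, the resulting bound on the ratio of the second term to the first tends uniformly to $\frac43y(1+\frac23y)^2/(1+y^2)^2$. The maximum of this function is below $1$, because
\begin{equation}
(1+y^2)^2-\tfrac43y\big(1+\tfrac23y\big)^2=\tfrac{22}{81}y^4+\tfrac2{81}y^2(4y-3)^2+\tfrac13(y^4-4y+3)>0 .
\end{equation}
So for a fixed large $\beta$, $\Im T_{-,J}\ge c\,g\,\varphi\,s^{-1/2}e^{-J\xi(12)}$. By \eqref{contour}, $|T_{-,J}|\le Cg\,s^{-1/2}\log^2\!s\;e^{-J\xi(3.9)}$. Hence \eqref{ineq} holds for small $g$, and the theorem gives elastic amplitudes with $\lambda<0$.

\section{Conclusions and open directions}\label{s:concl}

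\subsection{Summary}

We have shown that regular amplitudes with exact elastic unitarity come arbitrarily close, at low energies, to every once-subtracted amplitude that obeys the unitarity inequalities. The region of couplings that they fill therefore contains the exact primal region in its closure, and it is contained in the region allowed by the dual bounds. Wherever these two regions agree, elastic unitarity gives no further constraint.

We have not verified any particular numerical value. The published primal solutions satisfy \eqref{ineq} on a grid of energies and spins, while the theorem needs it exactly.

\subsection{Open directions}

\paragraph{Does a fixed number of subtractions give stronger bounds?} The Regge intercept of $T'$ in the elastic region, and the number of its narrow resonances, are not bounded as $\varepsilon\to0$. Bounds that use elastic unitarity together with a limit on either quantity are not excluded.

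\paragraph{Can faster growth be allowed?} We used $a<1$ to make the partial waves of the corrections small at high energy. Inputs with a constant or rising total cross section are not covered.

\paragraph{What does multi-particle unitarity exclude?} The screening terms place a large double spectral density in the region $s,t\ge16$. Nothing in the two-to-two conditions forbids this. The equations of multi-particle unitarity discussed in \cite{TZ} might.

\appendix

\section{The unitarity integral}\label{a:int}

Here we prove Lemma~\ref{l:int}. Put $\nu=(s-4)/4\le13/4$ and $t=2\nu(\cosh\xi-1)$, with $\xi=\xi'+i\vartheta$. By reflection we may take $\xi'\ge0$ and $0\le\vartheta\le\pi$. Projecting the intermediate direction onto the scattering plane gives
\begin{equation}\label{loop}
\langle G\rangle_s=\int_0^1\frac{r\,dr}{\sqrt{1-r^2}}\oint\frac{d\xi_1}{2\pi i}\,G(t_1,t_2),\qquad t_j=2\nu(r\cosh\xi_j-1),\quad\xi_2=\xi-\xi_1 .
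\end{equation}
The loop winds once around the cylinder $\mathbb C/2\pi i\mathbb Z$. The integrand is singular only where some $\xi_j$ is real modulo $2\pi i$ with $|\Re\xi_j|\ge\xi(\tau_j)$. The loop is pinched only for real $\xi\ge\xi(\tau_1)+\xi(\tau_2)$, which proves the statement about the cut.

\paragraph{The contour.} Let $\alpha=\xi(3)$, so that $e^\alpha\ge5/2$. For $\xi'\le2\alpha$ use the loop $\Re\xi_1=\xi'/2$, on which both $t_j$ lie inside the ellipse through $3$. For $\xi'>2\alpha$ use the polygon with vertices
\[
\alpha,\quad\alpha+\tfrac{i\vartheta}2,\quad\xi'-\alpha+\tfrac{i\vartheta}2,\quad\xi'-\alpha+i\pi+\tfrac{i\vartheta}2,\quad\alpha+i\pi+\tfrac{i\vartheta}2,\quad\alpha+2\pi i .
\]
On it, for each $j$, either $t_j$ is inside that ellipse or $\Im\xi_j$ is at distance at least $\vartheta/2$ from $2\pi\mathbb Z$. Hence $d(t_j)\ge c\vartheta\ge c'd(t)$. The numbers $x_j=\nu e^{\Re\xi_j}\ge3$ satisfy
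\[
|t_j|\le x_j+10,\qquad x_1x_2\le\nu(\Lambda+7),\qquad x_j\le\tfrac25(\Lambda+7).
\]
So the loop integral of $|G|$ is at most $C\vartheta^{-1/4}\mathcal G(\Lambda)$. There is room for Cauchy's estimate, which bounds the loop integral of $(4+|t_j|)|\partial_jG|$ by $C\vartheta^{-5/4}\mathcal G(\Lambda)$.

\paragraph{Derivatives.} For $\xi'\ge2\alpha$, the operators $t\partial_t$ and $(s-4)\partial_s$ are bounded combinations of $\partial_\xi$ and of $\nu\partial_\nu$ at fixed $\xi$. Acting on the integrand of \eqref{loop},
\begin{align}
\partial_\xi&=\frac{r\sinh\xi_1\sinh\xi_2}{\sinh\xi}\,\partial_r-\frac{\cosh\xi_1\sinh\xi_2}{\sinh\xi}\,\partial_{\xi_1},\\
\nu\partial_\nu&=\Big(r-\frac{\sinh\xi_1+\sinh\xi_2}{\sinh\xi}\Big)\partial_r+\frac{\cosh\xi_1-\cosh\xi_2}{r\sinh\xi}\,\partial_{\xi_1},
\end{align}
as one checks on $t_1$ and $t_2$. The coefficients and their derivatives are bounded on the contour, apart from a factor $1/r$ that cancels against the measure.

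For $r\le1-\vartheta/4$ we integrate by parts, which costs a factor $\vartheta^{-1/2}$. The range $r\ge1-\vartheta/4$ has measure $O(\vartheta^{1/2})$, and there we use Cauchy's estimate. Together,
\begin{equation}
|\langle G\rangle|+(4+|t|)\,|\partial_t\langle G\rangle|+(s-4)\,|\partial_s\langle G\rangle|\le C\,\mathcal G(\Lambda)\,d(t)^{-3/4}.
\end{equation}
Inside the ellipse $\xi'=2\alpha$ the same bound holds by the maximum principle.

Integrating along arcs $|t|={\rm const}$ gives the sup bound. To compare two points at relative distance $\ell$, move both along such arcs until $d\ge c\ell$, and join them there. Each part of this path costs $C\mathcal G\ell^{1/4}$. \qed

\section{The Regge weight}\label{a:hi}

Here we prove Lemma~\ref{l:hi}. Unmarked constants are independent of $\delta$, $\kappa$, $R$ and $L$.

\paragraph{Choice of $\kappa$ and $R$.} The number $(1-t/R)^\kappa$ has argument at most $\pi\kappa$, and its modulus differs from $(|t|_+/R)^\kappa$ by at most $2$. Hence
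\begin{equation}
\big|\log|b(t)|-\log\bb(|t|)\big|\le C\kappa,\qquad|\arg b|\le\pi,\qquad\bb(2r_0)\le e^{C\kappa}\bb(r_0).
\end{equation}
For $\Re s\le s_\flat$ and for $|s|\ge60$, $\Re\omega$ is negative and bounded away from zero. We take $\kappa$ so small that $|b^\omega|\le1$ in these regions, that $|b|\ge100$, and that $\kappa\sup|\omega|$ is below a small absolute constant.

For $|t|\le R$ we have $|b^\omega|\le C_\delta$, with $C_\delta$ independent of $R$. Now take $R\ge r_0^2$ with $\sqrt R\gg C_\delta$. Since $p\le R^{-1/2}$ for $|t|\le\sqrt R$, this proves \eqref{three}.

\paragraph{The source.} We have $|D_J|\le C'e^{-J\xi(R-1)}$ and $|P_J(z)|\le e^{J\Re\xi(t)}$, with $e^{\Re\xi(t)-\xi(R-1)}\le1.1\,|t|_+/R$. Summing the tail for $|t|\le R/2$, and the first $L$ terms otherwise, gives
\[
|D^{>L}|\le C'w\,(3|t|_+/R)^L,
\]
with $C'$ independent of $L$. On the support of $D$ we have $\gamma\ge2L$, so $|b^{-\gamma}D^{>L}|\le C'w\,p^L(4/100)^L$. H\"older differences in $s$ cost only powers of $L$. Thus $\|b^{-\gamma}D^{>L}\|_L\le e^{-2L}$ for large $L$.

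\paragraph{The sup bound for $s>s_c$.} Let
\[
\Phi(x)=p(x)^L\bb(x)^\gamma=(x_+/R)^L\,\bb(x)^{\gamma-L}.
\]
For $x\ge r_0$ its logarithmic slope lies between $L$ and $\gamma$. Also $\Phi(r_0)\le1$. If $x_1,x_2\le\Lambda/2$ and $x_1x_2\le200\Lambda$, then
\begin{equation}\label{super}
\Phi(x_1)\Phi(x_2)\le\Phi(\Lambda/2).
\end{equation}
This is clear if one $x_j$ is below $r_0$. Otherwise, for $\gamma\le L$ write $\Phi=p^{L-\gamma}(x/R)^\gamma$. For $\gamma\ge L$, $\log\Phi$ is convex in $\log x$, so $\Phi(x_1)\Phi(x_2)\le\Phi(r_0)\Phi(x_1x_2/r_0)$.

We have $H=\M[2U_n+b^\gamma\hat F,\,b^\gamma\hat F]$. At fixed $s$ put $\mathcal N=\varphi\,(\|U_n\|_-+\|\hat F\|_L)\|\hat F\|_L$, with sup norms. Lemma~\ref{l:int} and \eqref{super} give
\begin{equation}
|H|\le C\mathcal Ne^{C\kappa\gamma}\,w(\Lambda)\,\Phi(\Lambda/2),\qquad|t|\le\Lambda .
\end{equation}
For $|t|\ge\frac32r_0$ we gain the factor $\Phi(|t|/2)/\Phi(|t|)\le(2/3)^{\min(\gamma,L)}$. For smaller $|t|$ the gain comes from $\Pi$. Put $H_0=C\mathcal Ne^{C\kappa(\gamma+L)}\Phi(r_0)$. Cauchy's estimate on $|t|=2r_0$ gives
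\begin{equation}
|H-\Pi H|\le H_0\big(\tfrac34\big)^{L/2}\quad\big(|t|\le\tfrac32r_0\big),\qquad |\Pi H|\le L\,H_0\Big(\frac{p(|t|)}{p(r_0)}\Big)^{L/2}\quad(\text{all }t).
\end{equation}
For $|t|\ge\frac32r_0$, the second bound is at most $C\mathcal NLe^{C\kappa(\gamma+L)}(2/3)^{L/2}\Phi(|t|)$. For all $t$ it is at most $C\mathcal NL\,(C_\delta'R^{-1/2})^L$. The factors $e^{C\kappa\gamma}$ and $e^{C\kappa L}$ are beaten by these gains, by the choice of $\kappa$. We obtain
\begin{equation}\label{gain}
|b^{-\gamma}(H-\Pi H)|\le C\mathcal Ne^{-c\min(\gamma,L)}\,w\,p^L,\qquad|\Pi H|\le C\mathcal Ne^{-cL}.
\end{equation}

\paragraph{H\"older bounds.} The expressions in \eqref{gain} depend on $s$ through $U_n$, $\hat F$, the kinematics and $\gamma$. Differences in the first three obey \eqref{gain} with H\"older norms, by multilinearity and Lemma~\ref{l:int}.

The bounds \eqref{gain} persist for complex $\gamma'$ with $|\gamma'-\gamma|\le\min(\gamma,1)$, since $|\arg b|\le\pi$. Also $(s-s_c)\gamma'(s)\le C\gamma$. By Cauchy's estimate, replacing $\gamma(s)$ by $\gamma(s')$ with $s'>s$ costs a factor
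\[
C(1+\gamma)\min\Big(1,\frac{s'-s}{s-s_c}\Big),
\]
and $1+\gamma$ is absorbed by the exponential. Since $\hat F$ vanishes at $s_c$, we have $|\hat F(s)|\le(s-s_c)^\mu\|\hat F\|_L\,w\,p^L$. The product of these two bounds is $O(|s'-s|^\mu)$, uniformly in $L$.

On $[s_c,s_*]$ we have $\|U_n\|_-\le C$, and $\varphi$ supplies the factor $\delta^{1/2-\mu}$. On $[s_*,17]$ the norm of $U_n$ is large but independent of $L$, and \eqref{gain} supplies $e^{-cL}$. Since $\|\hat F\|_L\le Ce^{-L}$,
\begin{equation}
\|\hat A'\|_L\le e^{-2L}+\big(C\delta^{1/2-\mu}+o(1)\big)e^{-L}\le e^{-L}
\end{equation}
for small $\delta$ and large $L$. Likewise $\|\one_{s>s_c}\Pi H\|\to0$.

For $s<s_c$ we have $\gamma<0$, so $|b^\gamma|\le1$ and $|\gamma\partial_\gamma b^\gamma|\le C$. The same use of $\hat F(s_c)=0$ gives $\|b^\gamma\hat F\|\le Ce^{-L}$ there. Then \eqref{bilinear} gives $\|\one_{s<s_c}H\|\to0$. \qed

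\section{Narrow resonances}\label{a:lo}

Here we prove Lemma~\ref{l:lo}.

\paragraph{The $K$-matrix is bounded.} The amplitude $V(s,t)+V(s,u)$ differs from $T_0$ by a function with $[\,\cdot\,]_s\le\delta^{1/8}$. By \eqref{square}, $|S_J-1|^2\le C\varphi^2m_J$. For $s\ge4+3\delta$, Lemma~\ref{l:margin} gives
\[
1-|S_J|^2\ge4\varphi\big(c_0\varphi^{1/2}m_J-C\delta^{1/8}m_J^{1/2}\big).
\]
If $|S_J-1|\ge\frac12$, then $\varphi$ and $m_J$ are bounded below, so $1-|S_J|^2\ge c$ for small $\delta$. Hence $|1+S_J|\ge c$ on $I$. Moreover $\Im K_J=(1-|S_J|^2)/|1+S_J|^2\ge-\frac14$.

The functions $S_J$ are holomorphic in the upper half $\mathcal U^+$ of the rectangle. They are H\"older up to its boundary, with a bound that does not depend on its height. On $I_1$ we have $\Im(K_J-\cC v_J)\ge-\frac14$. We choose the height so small that $K_J$ is bounded on $\mathcal U^+$, and that there $\Im(K_J-\cC v_J)\ge-\frac12$ and $\Re\gamma\ge L$.

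The pole terms in \eqref{CDD} have non-negative imaginary part. So $\Im\tilde K_J\ge-\frac12$, and $\tilde S_J=-1+2/(1-i\tilde K_J)$ is holomorphic on $\mathcal U^+$ with $|\tilde S_J|\le5$. It is H\"older up to the boundary, including at the points $x_j$. Since $\Re\gamma\ge L$, the function $\hat h/(w\,p^L)$ is bounded uniformly in $N$. This gives the logarithmic bound on its Cauchy transform.

\paragraph{The limit $N\to\infty$.} The bracket in \eqref{CDD} is the error of a Riemann sum. Away from $I_0$ it is $O(1/N)$ together with its derivatives. So $\hat h\to0$ in H\"older norm outside any neighborhood of $I_0$, both on $I$ and in $\mathcal U^+$.

Extend $\hat h$ to the lower half of $\mathcal U$ by reflection. Let $\phi$ be a smooth symmetric cutoff, supported in $\mathcal U$ and equal to $1$ near $I_0$. The Cauchy--Pompeiu formula gives
\begin{equation}
\cC\Im\hat h-\hat h=\frac1\pi\iint\frac{\hat h\,\bar\partial\phi}{s'-s}\,d^2s'+\cC\big[(1-\phi)\Im\hat h\big]-(1-\phi)\hat h .
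\end{equation}
The left side has no jump across $I_1$, so it is holomorphic on $\mathcal U$. The right side involves $\hat h$ only away from $I_0$, so it tends to zero in $C^\mu$. The support of $\phi$ can be taken arbitrarily close to $I_0$. The same formula then shows that $\cC\Im\hat h\to0$ outside any neighborhood of $I_0$. This includes the point $s_c$, so both statements hold for $\cC_0$. \qed

\end{document}
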